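\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Hybrid Moment Bounds on Twisted L-Functions]{Hybrid Moment Bounds on Twisted L-Functions Associated to Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

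\begin{abstract}
Let $f$ be a holomorphic newform of even weight $k\ge4$ and level $N$, and let $\chi$ denote a non-principal character modulo a prime $Q\nmid N$. We prove that
\[ \int_{-T}^{T}|L(\half+it,f_\chi)|^6\,dt\ll (QT)^{2+\eps}\qquad (T^2\le Q\le T^4) \]
and
\[ \sum_{\chi}\max_{|t|\le T}|L(\half+it,f_\chi)|^{32}\ll Q^{\frac{23}{2}+\eps}T^8\qquad (Q\ge T^4). \]
The first bound has Weyl strength in both aspects. The second passes the Burgess exponent, even after summing over all characters. We combine an amplified second moment with a large sieve inequality in $t$ and with traces of matrices built from hypergeometric sums.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Hybrid Bounds}
Fix a holomorphic newform $f$, and let $f_\chi$ be its twist by a primitive character of conductor $Q$. For $|t|\le T$ and $T\ge1$, convexity gives $L(\half+it,f_\chi)\ll (QT)^{1/2+\eps}$. One would like to replace this by the hybrid Weyl bound
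\begin{equation}\label{eq:weyl}
L(\half+it,f_\chi)\ll (QT)^{\frac13+\eps},
\end{equation}
or better, by the mean value estimate
\begin{equation}\label{eq:sixth}
\int_{-T}^{T}|L(\half+it,f_\chi)|^6\,dt\ll (QT)^{2+\eps},
\end{equation}
which also limits how often the size in \eqref{eq:weyl} can be attained.

In the $t$-aspect, \eqref{eq:weyl} is due to Good \cite{Good} for level one and to Booker, Milinovich and Ng \cite{BMN} for general level. Jutila \cite{Jutila} proved \eqref{eq:sixth} for $Q=N=1$. This is the analogue of Heath-Brown's twelfth moment of the zeta function \cite{HB}. A pointwise exponent slightly below $\frac13$ is obtained for level one in \cite{HMSS}.

In the $Q$-aspect, subconvexity began with Duke, Friedlander and Iwaniec \cite{DFI}. The Burgess exponent $\frac38$ was reached by Bykovski\u\i\ \cite{Byk} and by Blomer and Harcos \cite{BH}. The exponent $\frac13$ is known for quadratic characters at the central point \cite{CI}, and for high powers of a fixed prime \cite{BM,GLQ}.

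Bounds in both aspects were given in \cite{BH,Munshi,Wu}. Kuan \cite{Kuan} then proved
\[ L(\half+it,f_\chi)\ll Q^{\frac38+\frac\theta4+\eps}\,T^{\frac1{3-2\theta}+\eps}, \]
where $\theta$ is an admissible exponent toward the Ramanujan--Petersson conjecture. Yang \cite{Yang} obtained $(QT)^{3/8+\eps}$, and for prime $Q$ Fan and Sun \cite{FS} obtained $Q^{3/8+\eps}T^{1/3+\eps}$.

All of these hybrid bounds are pointwise, and none has a $Q$-exponent below $\frac38$. We consider prime moduli with $Q\ge T^2$, and prove bounds with smaller exponents that remain valid after integrating over $t$ or summing over $\chi$.

In the following statements, $f$ is a newform of even weight $k\ge4$, level $N$ and trivial nebentypus, $Q\nmid N$ is prime, and $\chi$ is a non-principal character modulo $Q$. Implied constants depend only on $f$ and $\eps$.

\begin{theorem}\label{thm:t}
For $1\le T\le Q^{1/2}$ and every $\chi$,
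\[ \int_{-T}^{T}|L(\half+it,f_\chi)|^6\,dt\ll Q^{\eps}\min\Big\{Q^2T^2+Q^{\frac94}T,\ \ Q^{\frac{69}{32}}T^{\frac32}+Q^{\frac{17}{8}}T^{\frac74}\Big\}. \]
In particular, \eqref{eq:sixth} holds for $T^2\le Q\le T^4$.
\end{theorem}

\begin{theorem}\label{thm:chi}
For $1\le T\le Q^{1/4}$, put $L^*(\chi)=\max_{|t|\le T}|L(\half+it,f_\chi)|$. Then
\[ \sum_{\chi}L^*(\chi)^{32}\ll Q^{\frac{23}{2}+\eps}T^8. \]
Moreover, for $V\ge Q^{\frac{11}{32}+\eps}T^{\frac14}$,
\[ \#\{\chi: L^*(\chi)\ge V\}\ll Q^{3+\eps}T^2V^{-8}. \]
\end{theorem}

These theorems and their proofs give the following consequences.

\begin{corollary}\label{cor}
Let $1\le T\le Q^{1/2}$.
\begin{enumerate}
\item For $|t|\le T$,
\[ L(\half+it,f_\chi)\ll Q^\eps\times\begin{cases}(QT)^{1/3}& \text{if } T^2\le Q\le T^4,\\ Q^{3/8}T^{1/6}&\text{if } T^4\le Q\le T^{16/3},\\ Q^{23/64}T^{1/4}&\text{if } Q\ge T^{16/3}.\end{cases} \]
\item Fix $\kappa>0$ and suppose that $Q\le T^{10-\kappa}$. For every $\chi$, we have $|L(\half+it,f_\chi)|\le (QT)^{1/3}$ for all $t\in[-T,T]$ outside a set of measure $o(T)$.
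\item We have
\[ \sum_\chi\int_{-T}^{T}|L(\half+it,f_\chi)|^4\,dt\ll Q^\eps\big((QT)^{\frac53}+Q^{\frac{27}{16}}T^{\frac32}\big). \]
\end{enumerate}
\end{corollary}

For $Q\le T^8$, part (3) is the bound that \eqref{eq:weyl} and the large sieve would give.

\begin{remark}
We do not prove \eqref{eq:weyl} or \eqref{eq:sixth} in general. For bounded $T$ our exponent is $\frac{23}{64}$, which lies between $\frac13$ and $\frac38$. Composite moduli and the range $Q<T^2$ are not treated.
\end{remark}

Kuan amplifies within the family of all characters modulo $Q$. We follow Bykovski\u\i\ \cite{Byk} and Blomer and Harcos \cite{BH} instead, and amplify within the cusp forms of level $QN$. They estimate the off-diagonal terms one at a time, whereas we find cancellation among these terms.

Two features of the off-diagonal sum allow us to handle many large values together. First, $t$ enters only through a factor $|a/d|^{it}$ and a scalar, so a large sieve inequality treats all ordinates at once. Second, different characters contribute nearly orthogonal kernels to a single positive semi-definite matrix.

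Several devices are borrowed. Merging two variables into one residue class before applying H\"older's inequality goes back to Burgess \cite{Burgess}; see \cite{KMS} for its use with trace functions. Our complete sums are estimated as in Fouvry, Kowalski and Michel \cite{FKM}. Traces of powers are used to bound singular values by Guth and Maynard \cite{GM} and, for Kloosterman sums, by Pascadi \cite{Pascadi}.

\subsection{Structure of this paper}
Section \ref{sec:prep} collects the algebraic and analytic tools. In section \ref{sec:amp} we build an amplifier with two factors, which reduces the problem to a twisted second moment $\Psi(n)$. Section \ref{sec:diag} estimates the diagonal and degenerate portions of $\Psi(n)$ (proposition \ref{prop:moment}).

In section \ref{sec:setup} we remove the dependence on $t$ from the off-diagonal portion. What remains is a mean square of the form
\[ \sum_\chi\sum_m\Big|\sum_{b\le B}\sum_{c\le C}u_bv_c\,\beta(m-bc)K_\chi\Big(\frac{bc}{m}\Big)\Big|^2, \]
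where $K_\chi$ is a hypergeometric sum. This is bounded in section \ref{sec:trace} (proposition \ref{prop:energy}). In section \ref{sec:proof} we choose $B$ and $C$ and deduce the results above.

\section{Preparations}\label{sec:prep}
Write $f(z)=\sum_{n\ge1}A(n)n^{(k-1)/2}e(nz)$, so that $L(s,f_\chi)=\sum A(n)\chi(n)n^{-s}$. We may assume that $Q$ is large. Throughout,
\[ 1\le T\le Q^{1/2},\qquad \alpha=\frac1{\log Q}. \]
The notation $F\preceq G$ means that $F\ll_{f,\eps}Q^\eps G$ for every $\eps>0$. A set of real numbers is \emph{well spaced} if its elements differ by at least $1$. We write $\mathfrak g(\chi)$ for the Gauss sum.

\subsection{A hypergeometric sum}
For $y\in\F_Q^\times$ define
\[ K_\chi(y)=\frac1{\sqrt Q}\sum_{x_1x_2=y}\overline\chi(1+x_1)\chi(1+x_2), \]
and put $K_\chi(b/m)=0$ when $Q\mid m$. Exchanging $x_1$ and $x_2$ shows that $K_\chi$ is real. A direct computation gives $K_\chi(1)=-\chi(-1)Q^{-1/2}$.

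\begin{proposition}\label{prop:katz}
On $\mathbb P^1\setminus\{0,1,\infty\}$, the function $\pm K_\chi$ is the trace function of a lisse sheaf of rank $2$ which is tame and pure of weight $0$. Its geometric monodromy group is $\mathrm{SL}_2$. Its local monodromy at $1$ is a non-trivial unipotent element. Its local monodromy at $\infty$ is non-scalar, with semisimplification $\chi\oplus\overline\chi$. In particular $|K_\chi|\le2$.
\end{proposition}

\begin{proof}
Consider Katz's hypergeometric sheaf for the disjoint pairs of characters $(1,1)$ and $(\chi,\overline\chi)$. Its trace function \cite[8.2.7]{Katz} is
\[ -\sum_{x_1x_2=yy_1y_2}e\Big(\frac{x_1+x_2-y_1-y_2}{Q}\Big)\overline\chi(y_1)\chi(y_2). \]
Substituting $x_i\mapsto -x_iy_i$ and summing over $y_1,y_2$ turns this into $-\chi(-1)Q^{3/2}K_\chi(y)$.

By \cite[Theorem 8.4.2]{Katz}, the sheaf is geometrically irreducible and tame, and it is lisse of rank $2$ and weight $3$ away from $0,1,\infty$. Its local monodromy is a unipotent Jordan block at $0$ and a pseudo-reflection of determinant $1$ at $1$. At $\infty$ it has the characters $\chi,\overline\chi$, in a single Jordan block if they coincide.

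The determinant is therefore unramified everywhere, and so geometrically trivial. An irreducible algebraic subgroup of $\mathrm{SL}_2$ that contains a non-trivial unipotent element is all of $\mathrm{SL}_2$. It remains to normalize the weight.
\end{proof}

Let $2B<Q$. By a \emph{factor} we mean a function
\[ z\longmapsto K_\chi\Big(\frac{\mu-i}{z+\mu}\Big),\qquad i,\mu\in\Z,\quad -B\le i<\mu\le B. \]
The factors with data $(\chi,i,\mu)$ and $(\chi',i',\mu')$ are called \emph{linked} if $i=i'$, $\mu=\mu'$ and $\chi'^2=\chi^{\pm2}$.

\begin{proposition}\label{prop:corr}
Let $F$ be a product of at most six factors, one of which is linked to none of the others. Then, for all $\xi\in\Z$ and $H\ge1$,
\[ \sum_{z\bmod Q}F(z)e\Big(\frac{\xi z}Q\Big)\ll\sqrt Q,\qquad \sum_{|z|\le H}F(z)\ll\Big(\sqrt Q+\frac H{\sqrt Q}\Big)\log Q. \]
\end{proposition}

\begin{proof}
Let $\mathcal F_1,\mathcal F_2,\dots$ be the pull-backs of the sheaves of proposition \ref{prop:katz} that correspond to the factors, the first being the unlinked one. In the affine line, the adjoint sheaf of the factor $(\chi,i,\mu)$ is singular exactly at $-i$ and $-\mu$. At $-\mu$ its characters are $\chi^2,1,\overline\chi^2$. Since $i<\mu$ and $2B<Q$, two factors with geometrically isomorphic adjoint sheaves must be linked.

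Let $G$ be the geometric monodromy group of the direct sum of the $\mathcal F_\nu$ and the Artin--Schreier sheaf of $e(\xi z/Q)$. Its Lie algebra $\mathfrak h$ is reductive. The kernel $\mathfrak k_\nu$ of $\mathfrak h$ on $\mathcal F_\nu$ satisfies $\mathfrak h/\mathfrak k_\nu\cong\Ad\mathcal F_\nu$ as $G$-modules. Hence $\mathfrak k_1\ne\mathfrak k_\nu$ for $\nu\ne1$.

It follows that the simple ideal complementary to $\mathfrak k_1$ acts by the standard representation on $\mathcal F_1$ and trivially on every other summand. The tensor product thus has no coinvariants, and its $H^2_c$ vanishes. The dimension of $H^1_c$ is $O(1)$ by the Euler--Poincar\'e formula. Deligne's theorem \cite{Deligne} gives the first bound, and the second follows by completion.
\end{proof}

\subsection{Analytic information}
For $-\frac{k-1}2<\sigma<0$ we have the absolutely convergent integral
\begin{equation}\label{eq:bessel}
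J_{k-1}(4\pi\sqrt y)=\frac1{2\pi i}\int_{(\sigma)}\gamma(s)y^{-s}\,ds,\qquad \gamma(s)=(2\pi)^{-2s}\frac{\Gamma(\frac{k-1}2+s)}{\Gamma(\frac{k+1}2-s)}.
\end{equation}
Put $\Gamma_\pm(s)=\Gamma(1-s)(2\pi)^{s-1}e^{\pm\pi i(s-1)/2}$. By Stirling's formula,
\begin{equation}\label{eq:stirling}
\gamma(s)\ll(1+|s|)^{2\re s-1},\qquad \Gamma_\pm(s)\ll(1+|s|)^{\frac12-\re s},
\end{equation}
for $-\frac{29}{20}\le\re s\le0$ and $-2\le\re s\le\frac12$ respectively.

For $x\in\mathbb R\setminus\Z$, the series $\sum_{m\ge1}e(mx)m^{-s}$ continues to an entire function. For $\re s<0$, Hurwitz's formula says that it equals $\sum_{r\in\Z}\Gamma_{\sgn(r-x)}(s)|r-x|^{s-1}$. Let
\[ F_\chi(s,x)=\sum_{m\ge1}\chi(m)e(mx)m^{-s}, \]
and expand $\chi$ in additive characters. If $c\nmid z$, we find that $F_\chi(s,\frac z{Qc})$ is entire and that, for $\re s<0$,
\begin{equation}\label{eq:hurwitz}
F_\chi\Big(s,\frac z{Qc}\Big)=\frac{\chi(-1)}{\mathfrak g(\overline\chi)}\sum_{a\equiv-z\ (c)}\overline\chi\Big(\frac{a+z}c\Big)\Gamma_{\sgn a}(s)\Big|\frac a{Qc}\Big|^{s-1}.
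\end{equation}

\subsection{Three auxiliary estimates}

\begin{lemma}\label{lem:shift}
For $|t|\le T$,
\[ L(\half+it,f_\chi)\ll1+\log Q\max_{|t'-t|\le\log Q}|L(\half+\alpha+it',f_\chi)|. \]
\end{lemma}

\begin{proof}
Integrate $L(\half+it+z,f_\chi)e^{z^2}/z$ over the two lines $\re z=\pm\alpha$. The ranges $|\operatorname{Im}z|>\log Q$ contribute $O(1)$ by convexity. In the remaining ranges, the functional equation gives $L(\half-\alpha+it',f_\chi)\ll|L(\half+\alpha+it',f_\chi)|$.
\end{proof}

\begin{lemma}\label{lem:sieve}
Let $M,U\ge1$, and let $\cT\subset[-U,U]$ be well spaced. For any complex numbers $z_{a,d}$ indexed by positive integers with $ad\le M$,
\[ \sum_{t\in\cT}\Big|\sum_{a,d}z_{a,d}\Big(\frac ad\Big)^{it}\Big|^2\ll M^\eps(M+U\sqrt M)\sum_{a,d}|z_{a,d}|^2. \]
\end{lemma}

\begin{proof}
At the cost of logarithms, assume that $a\asymp A_1$ and $d\asymp A_2$. By Gallagher's inequality $|F(t)|^2\le\int_{t-1/2}^{t+1/2}(|F|^2+2|FF'|)$, it is enough to bound the integral of the square over $[-2U,2U]$. A Fej\'er kernel bounds this integral by
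\[ O\Big(U\sum_{|\log(ad'/a'd)|\le1/U}|z_{a,d}z_{a',d'}|\Big). \]
For given $(a,d)$, the number of admissible $(a',d')$ is
\[ \ll\min(A_1,A_2)\big(1+\max(A_1,A_2)/U\big)\ll\sqrt M+M/U.\qedhere \]
\end{proof}

Finally, the approximate functional equation \cite[Theorem 5.3]{IK} expresses $L(\half+it,f_\chi)$ through Dirichlet polynomials of length $(QT)^{1+\eps}$. The discrete hybrid mean value theorem \cite[Chapter 7]{Mont} then gives the standard bound
\begin{equation}\label{eq:second}
\sum_\chi\sum_{t\in\cT_\chi}|L(\half+it,f_\chi)|^2\preceq QT
\end{equation}
for any well spaced sets $\cT_\chi\subset[-T,T]$.

\section{Amplifying with two factors}\label{sec:amp}
Put $N_0=\max(N,2)$. Choose an orthogonal basis of $S_k(\Gamma_0(QN_0))$ that contains a multiple of $f$ and consists of eigenforms of the Hecke operators $T_n$ with $(n,QN_0)=1$. Write $\lambda_g(n)$ for the normalized eigenvalues, which are real, and $\rho_g(m)m^{(k-1)/2}$ for the Fourier coefficients. Scale the basis so that Petersson's formula \cite[Chapter 14]{IK} reads
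\begin{equation}\label{eq:petersson}
\sum_g\rho_g(m)\overline{\rho_g(m')}=\delta_{m=m'}+2\pi i^{-k}\sum_{N_0\mid c}\frac{S(m,m';Qc)}{Qc}J_{k-1}\Big(\frac{4\pi\sqrt{mm'}}{Qc}\Big).
\end{equation}
For the multiple of $f$ we then have $|\rho_g(1)|^2\asymp Q^{-1}$.

The series $D_g(s)=\sum\rho_g(m)\chi(m)m^{-s}$ extends to an entire function. For $(n,QN_0)=1$ define
\[ \Psi(n)=\Psi(n;\chi,t)=Q\sum_g\lambda_g(n)|D_g(\half+\alpha+it)|^2. \]

For $\cL$ sufficiently large in terms of $f$, with $2\cL<Q$, set
\[ \mathcal A_\cL(g)=\Big(\sum_{\cL<\ell\le2\cL}A(\ell)^2\Big)^{-1}\sum_{\cL<\ell\le2\cL}A(\ell)\lambda_g(\ell), \]
where $\ell$ runs over primes. Then $\mathcal A_\cL(f)=1$. We have $|A(\ell)|\le2$, and the first sum is $\asymp\cL/\log\cL$ by the prime number theorem for $L(s,f\times f)$.

Let $B$ and $C$ be positive integers, and put $X=BC$. We allow two choices, in which $B_0$ is a large constant depending on $f$.
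\begin{enumerate}
\item[(I)] $C=1$ and $B_0\le B\le\sqrt Q$. We take $\mathcal A_1=\mathcal A_{\sqrt B/2}$ and $\mathcal A_2=1$.
\item[(II)] $B_0\le B,C\le\sqrt Q/T$ and $X\le Q^{4/5}$. We take $\mathcal A_1=\mathcal A_{\sqrt B/2}$. We take $\mathcal A_2$ to be $\mathcal A_{\sqrt C/2}$ or $\mathcal A_{\sqrt C/8}$, chosen so that $\mathcal A_1$ and $\mathcal A_2$ use disjoint sets of primes.
\end{enumerate}
In both cases
\begin{equation}\label{eq:Xsize}
X\le Q^{4/5},\qquad XT\le Q.
\end{equation}
The Hecke relations give
\[ \mathcal A_1(g)^2=\kappa_1+\sum_bw_b\lambda_g(b),\qquad \mathcal A_2(g)^2=\kappa_2+\sum_cw_c'\lambda_g(c). \]
Here $b\asymp B$ with $b\le B$, and $c\asymp C$ with $c\le C$. Every $b$ is coprime to every $c$, and
\[ w_b\preceq B^{-1},\quad w_c'\preceq C^{-1},\quad \kappa_1\preceq B^{-1/2},\quad\kappa_2\preceq C^{-1/2}. \]
In case (I), $\kappa_2=0$ and $w_1'=1$. By positivity,
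\begin{equation}\label{eq:amp}
\begin{split}
|L(\half+\alpha+it,f_\chi)|^2\ll{}&\sum_{b,c}w_bw_c'\Psi(bc)+\kappa_1\sum_cw_c'\Psi(c)\\
&+\kappa_2\sum_bw_b\Psi(b)+\kappa_1\kappa_2\Psi(1).
\end{split}
\end{equation}

\section{The diagonal and degenerate portions}\label{sec:diag}
For $w$ complex and $a,d\neq0$, put $u=w+it$, $v=w-it$ and
\[ \Phi_{a,d}(y)=\frac1{2\pi i}\int_{(-29/20)}\gamma(s)\Gamma_{\sgn a}(u+s)\Gamma_{\sgn d}(v+s)y^s\,ds. \]
This depends on $a$ and $d$ only through their signs. By \eqref{eq:stirling}, the integral converges absolutely for $\frac12<\re w<\frac75$.

Suppose that $w=\frac12+\alpha$ and $|t|\le T+\log Q$. For $j\in\{0,1\}$ we may move the contour to $\re s=-\alpha-j$, and on this line
\begin{equation}\label{eq:kernel}
\gamma(s)\Gamma_\pm(u+s)\Gamma_\pm(v+s)\preceq T^{2j}(1+|s|)^{-1-2\alpha}.
\end{equation}
Consequently, for $n\le Q$,
\begin{equation}\label{eq:Phi}
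|ad|^{w-1}\Phi_{a,d}\Big(\frac{|ad|}n\Big)\preceq|ad|^{-1/2}\min\Big(1,\frac{nT^2}{|ad|}\Big).
\end{equation}
Finally, define $\beta(0)=0$ and, for $h\neq0$,
\[ \beta(h)=\sum_{\substack{c\ge1,\ Q\nmid c\\ N_0\mid c,\ c\mid h}}c^{-2\alpha}\ll|h|^\eps. \]

\begin{proposition}\label{prop:moment}
Let $n\le Q/2$, $(n,N_0)=1$ and $|t|\le T+\log Q$. Then
\[ \Psi(n)=\Psi_o(n)+O\big(Q^\eps(Qn^{-1/2}+Tn^{1/2})\big), \]
where, with $w=\frac12+\alpha$ and $c_0=2\pi i^{-k}\chi(-1)$,
\[ \Psi_o(n)=c_0Q^{\frac12-2\alpha}\sum_{a,d\ne0}\overline\chi(a)\chi(d)\Big|\frac ad\Big|^{it}|ad|^{w-1}\Phi_{a,d}\Big(\frac{|ad|}n\Big)\beta(ad-n)K_\chi\Big(\frac n{ad}\Big). \]
In particular,
\begin{equation}\label{eq:trivial}
\Psi(n)\preceq Qn^{-1/2}+T\sqrt{Qn}.
\end{equation}
\end{proposition}

The proof occupies the next three subsections.

\subsection{Transforming the Kloosterman sums}
The function $Q\sum_g\lambda_g(n)D_g(u)\overline{D_g(\overline v)}$ is entire in $w$, and it equals $\Psi(n)$ at $w=\frac12+\alpha$. Assume first that $\frac43<\re w<\frac75$. The Hecke relations give
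\[ \lambda_g(n)D_g(u)=\sum_{n_1n_2=n}\frac{\chi(n_1)}{n_1^u}\sum_{m\ge1}\frac{\rho_g(mn_2)\chi(m)}{m^u}. \]
Apply \eqref{eq:petersson}. The diagonal contributes
\[ \Psi_d=Q(1-Q^{-2w})\zeta(2w)\sum_{n_1n_2=n}\chi(n_1)\overline\chi(n_2)n_1^{-u}n_2^{-v}. \]

In the other terms we insert \eqref{eq:bessel} with $\sigma=-\frac3{10}$. Everything converges absolutely by Weil's bound. Opening the Kloosterman sums, we get
\begin{multline*}
\Psi_K=2\pi i^{-k}\sum_{n_1n_2=n}\frac{\chi(n_1)}{n_1^u}\sum_{N_0\mid c}\frac1c\cdot\frac1{2\pi i}\int_{(\sigma)}\gamma(s)\Big(\frac{Q^2c^2}{n_2}\Big)^s\\
\times\sideset{}{^*}\sum_{x\bmod Qc}F_\chi\Big(u+s,\frac{n_2x}{Qc}\Big)F_{\overline\chi}\Big(v+s,\frac{\overline x}{Qc}\Big)\,ds.
\end{multline*}
Since $N_0\ge2$ divides $c$ and is coprime to $n_2x$, both functions $F$ are entire. For each fixed $c$ we move the contour to $\sigma=-\frac{29}{20}$, which is justified by \eqref{eq:stirling} and convexity. We then apply \eqref{eq:hurwitz} twice, calling the dual variables $a$ and $b$. The sum over $x$ becomes
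\begin{equation}\label{eq:charsum}
\sideset{}{^*}\sum_{\substack{x\bmod Qc\\ a\equiv-n_2x,\ b\equiv-\overline x\ (c)}}\overline\chi\Big(\frac{a+n_2x}c\Big)\chi\Big(\frac{b+\overline x}c\Big).
\end{equation}
This vanishes unless $(b,c)=1$ and $ab\equiv n_2\pmod c$.

Now put $d=n_1b$ and $\mathfrak c=n_1c$. The triples $(n_1,b,c)$ that survive correspond bijectively to the pairs $(d,\mathfrak c)$ with $N_0\mid\mathfrak c$ and $\mathfrak c\mid ad-n$; the inverse map is determined by $n_1=(d,\mathfrak c)$. Moreover,
\[ n_1^{-u}c^{1-2w}n_2^{-s}|b|^{v+s-1}=\mathfrak c^{1-2w}n^{-s}|d|^{v+s-1}. \]
Let $\cK(a,d,\mathfrak c)$ be $\chi(n_1)$ times \eqref{eq:charsum}. Using $\mathfrak g(\chi)\mathfrak g(\overline\chi)=\chi(-1)Q$, we arrive at the absolutely convergent expansion
\begin{equation}\label{eq:PsiK}
\Psi_K=c_0Q^{1-2w}\sum_{a,d\ne0}\Big|\frac ad\Big|^{it}|ad|^{w-1}\Phi_{a,d}\Big(\frac{|ad|}n\Big)\sum_{\substack{N_0\mid\mathfrak c\\ \mathfrak c\mid ad-n}}\mathfrak c^{1-2w}\cK(a,d,\mathfrak c).
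\end{equation}

\subsection{The character sums}
Suppose that $Q\nmid\mathfrak c$. The Chinese remainder theorem and the substitution $x\mapsto n_1x$ give
\[ \cK(a,d,\mathfrak c)=\sideset{}{^*}\sum_{x\bmod Q}\overline\chi(a+nx)\chi(d+\overline x). \]
If also $Q\nmid ad$, this equals $\sqrt Q\,\overline\chi(a)\chi(d)K_\chi(n/(ad))$.

Suppose instead that $Q\mid\mathfrak c$. Write $x\equiv-\overline b+cz\pmod{Qc}$ with $z$ modulo $Q$, so that $\overline x\equiv-b-b^2cz$. With $h=(ad-n)/\mathfrak c$, we obtain
\[ \cK(a,d,\mathfrak c)=\chi(n_1)\sum_{z\bmod Q}\overline\chi(\overline bh+n_2z)\chi(-b^2z)=\chi(-d^2\overline n)\big(Q\,\delta_{Q\mid h}-1\big). \]
In every case $|\cK|\le Q$.

\subsection{Continuation and estimation}
When $ad=n$, the sum $\cK$ equals $-\chi(-d\overline a)$ for $Q\nmid\mathfrak c$ and $(Q-1)\chi(-d\overline a)$ for $Q\mid\mathfrak c$. The sum over $\mathfrak c$ in \eqref{eq:PsiK} is then
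\[ \chi(-d\overline a)N_0^{1-2w}\zeta(2w-1)(Q^{2-2w}-1), \]
which is entire in $w$. The terms with $ad\ne n$ converge absolutely for $\frac12<\re w<\frac75$. We may therefore set $w=\frac12+\alpha$.

By \eqref{eq:Phi}, the terms with $ad=n$ are $\preceq Qn^{-1/2}$, and so is $\Psi_d$.

Next consider the terms with $ad\ne n$ in which $Q$ divides $ad$ or $\mathfrak c$. Here $ad$ is congruent to $0$ or $n$ modulo $Q$, and $|ad|\ge Q/2$. Their total is
\[ \preceq Q\sum_{j\ge1}(jQ)^{-\frac12+\eps}\min\Big(1,\frac{nT^2}{jQ}\Big)\preceq T\sqrt n. \]

The remaining terms make up $\Psi_o(n)$. Estimating them by \eqref{eq:Phi} and $|K_\chi|\le2$ gives \eqref{eq:trivial}. This proves proposition \ref{prop:moment}.\qed

\medskip
We insert this information into \eqref{eq:amp}. By \eqref{eq:trivial} and the restrictions in (I) and (II), each of the last three terms there is $\preceq Q/\sqrt X$. By \eqref{eq:Xsize} we also have $T\sqrt X\le Q/\sqrt X$. Hence, for $|t|\le T+\log Q$,
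\begin{equation}\label{eq:amp2}
|L(\half+\alpha+it,f_\chi)|^2\preceq\frac Q{\sqrt X}+\Big|\sum_{b,c}w_bw_c'\Psi_o(bc;\chi,t)\Big|.
\end{equation}

\section{Off-diagonal portion, removing the dependence on $t$}\label{sec:setup}
Let $\cX$ be a set of $R\ge1$ non-principal characters. For each $\chi\in\cX$, let $\cT_\chi$ be a well spaced set of $r\ge1$ points with $|t|\le T+\log Q$. We wish to estimate
\[ S_o=\sum_{\chi\in\cX}\sum_{t\in\cT_\chi}\Big|\sum_{b,c}w_bw_c'\Psi_o(bc;\chi,t)\Big|. \]
For $H\ge X$ define
\[ E(H)=\sup\sum_{\chi\in\cX}\sum_{m\in\Z}\Big|\sum_{b=1}^B\sum_{c=1}^Cu_bv_c\,y(m-bc)K_\chi\Big(\frac{bc}m\Big)\Big|^2. \]
The supremum is over all sequences $u$, $v$, $y$ bounded by $1$, with $y(h)=0$ for $|h|>H$.

\begin{proposition}\label{prop:setup}
With $M$ running over $1,2,4,\dots$, we have
\[ S_o\preceq\frac{\sqrt{QRr}}X\sum_MM^\eps\min\Big(1,\frac{XT^2}M\Big)\Big(1+\frac T{\sqrt M}\Big)^{1/2}E(2M+X)^{1/2}. \]
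\end{proposition}

\begin{proof}
In $\Psi_o$, fix the signs of $a$ and $d$ and restrict to $M\le|ad|<2M$. Take $j=0$ if $M\le XT^2$ and $j=1$ otherwise, and write $\Phi_{a,d}$ as an integral over $\re s=-\alpha-j$. By \eqref{eq:kernel}, this piece contributes
\[ \preceq\sqrt Q\,T^{2j}\sup_{\re s=-\alpha-j}\ \sum_{\chi\in\cX}\sum_{t\in\cT_\chi}\Big|\sum_{a,d}z_{a,d}\Big|\frac ad\Big|^{it}\Big|, \]
where
\[ z_{a,d}=\overline\chi(a)\chi(d)|ad|^{\alpha-\frac12+s}\sum_{b,c}\frac{w_b}{b^s}\frac{w_c'}{c^s}\,\beta(ad-bc)K_\chi\Big(\frac{bc}{ad}\Big). \]
These coefficients do not depend on $t$. We have $w_bb^{-s}\preceq B^{j-1}$ and $w_c'c^{-s}\preceq C^{j-1}$, and only the values $\beta(h)$ with $|h|\le2M+X$ occur. By the divisor bound,
\[ \sum_{\chi\in\cX}\sum_{a,d}|z_{a,d}|^2\preceq M^{-1-2j+\eps}X^{2j-2}E(2M+X). \]
Cauchy's inequality in $(\chi,t)$, followed by lemma \ref{lem:sieve} for each $\chi$, completes the proof.
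\end{proof}

\section{Off-diagonal portion, traces of matrices}\label{sec:trace}
In case (I), put
\[ \Delta(H)=\Big(\frac1B+\frac{\sqrt Q}H+\frac1{\sqrt Q}\Big)^{1/2}. \]
In case (II), fix $p\in\{2,3\}$ and put
\[ \Delta(H)=\frac1B+\Big(1+\frac Q{HC}\Big)^{1/p}\Big(\frac1{RB^{p-1}}+\frac1{\sqrt Q}\Big)^{1/p}. \]
The trivial bound for $E(H)$ is $O(RX^2H)$. We will show that one can save $\Delta(H)$.

\begin{proposition}\label{prop:energy}
For $H\ge X$, we have $E(H)\preceq RX^2H^{1+\eps}\Delta(H)$.
\end{proposition}

\subsection{Reduction to a family of matrices}
Extend $u_b$ by zero outside $1\le b\le B$. For $z\in\F_Q$, define a Hermitian matrix with indices $-B\le i,i'\le B$ by
\[ \mathcal P_z(i,i')=\sum_{\chi\in\cX}\sum_{\mu=1}^Bu_{\mu-i}\overline{u_{\mu-i'}}\,K_\chi\Big(\frac{\mu-i}{z+\mu}\Big)K_\chi\Big(\frac{\mu-i'}{z+\mu}\Big). \]
It is a sum of positive semi-definite matrices, and its diagonal entries lie in $[0,4RB]$.

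Let $\cD_z$ be obtained from $\mathcal P_z$ by replacing the diagonal with zeros, and let $\Lambda(z)$ be the largest eigenvalue of $\cD_z$. Since $\tr\cD_z=0$, we have $\Lambda(z)\ge0$. Also $\|\mathcal P_z\|\le4RB+\Lambda(z)$, and every eigenvalue $\lambda$ of $\cD_z$ satisfies $\lambda\ge-4RB$. Thus $\lambda^2(\lambda+4RB)\ge0$ for each of them, which gives
\begin{equation}\label{eq:Lambda}
\Lambda(z)^2\le\tr\cD_z^2,\qquad \Lambda(z)^3\le\tr\cD_z^3+4RB\tr\cD_z^2.
\end{equation}

In the sum defining $E(H)$, apply Cauchy's inequality to $c$. Then write $m=h+\mu c$ and average over $1\le\mu\le B$. The sum is at most
\[ \frac CB\sum_{c=1}^C\sum_{h\in\Z}\ \sum_{\chi\in\cX}\sum_{\mu=1}^B\Big|\sum_{|i|\le B}u_{\mu-i}\,y(h+ic)K_\chi\Big(\frac{\mu-i}{h\overline c+\mu}\Big)\Big|^2. \]
The part from the $\chi$-sum onward is the quadratic form of $\mathcal P_{h\overline c}$, evaluated at the vector $(y(h+ic))_i$. This vector has squared norm at most $2B+1$, and it vanishes unless $|h|\le2H$. So the sum defining $E(H)$ is
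\begin{equation}\label{eq:ELambda}
\ll C\sum_{c=1}^C\sum_{|h|\le2H}\big(RB+\Lambda(h\overline c)\big).
\end{equation}
The term $RB$ contributes $O(RX^2H/B)$, which is acceptable.

\subsection{Expanding the traces}
Let $p\in\{2,3\}$. Since $\cD_z$ has zero diagonal, $\tr\cD_z^p$ is a linear combination, with coefficients bounded by $1$ and independent of $z$, of $O(R^pB^{2p})$ products
\[ \prod_{\nu\bmod p}K_{\chi_\nu}\Big(\frac{\mu_\nu-i_\nu}{z+\mu_\nu}\Big)K_{\chi_\nu}\Big(\frac{\mu_\nu-i_{\nu+1}}{z+\mu_\nu}\Big). \]
In each product the indices $i_\nu$ are pairwise distinct. Hence the factor $(\chi_\nu,i_\nu,\mu_\nu)$ can only be linked to the factor $(\chi_{\nu-1},i_\nu,\mu_{\nu-1})$.

Proposition \ref{prop:corr} therefore applies unless all the $\mu_\nu$ are equal and $\chi_\nu^2=\chi_1^{\pm2}$ for all $\nu$. There are $O(RB^{p+1})$ such exceptional products, and we bound them trivially. This yields
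\begin{align}
\sum_{z\bmod Q}\tr\cD_z^p&\ll QRB^{p+1}+\sqrt Q\,R^pB^{2p},\label{eq:complete}\\
\sum_{|z|\le2H}\tr\cD_z^2&\preceq HRB^3+\Big(\sqrt Q+\frac H{\sqrt Q}\Big)R^2B^4.\label{eq:incomplete}
\end{align}

\subsection{Proof of proposition \ref{prop:energy}}
In case (I), Cauchy's inequality together with \eqref{eq:Lambda} and \eqref{eq:incomplete} gives
\[ \sum_{|h|\le2H}\Lambda(h)\preceq HRB^2\Delta(H). \]
By \eqref{eq:ELambda}, this is the claim.

In case (II), we deduce from \eqref{eq:Lambda} and \eqref{eq:complete} that
\[ \sum_{z\bmod Q}\Lambda(z)^p\ll Q(RB^2)^p\Big(\frac1{RB^{p-1}}+\frac1{\sqrt Q}\Big)\qquad(p=2,3). \]
Let $n(z)$ be the number of pairs $(h,c)$ in \eqref{eq:ELambda} with $h\equiv zc\pmod Q$. Then
\[ \sum_zn(z)\ll HC,\qquad\sum_zn(z)^2\ll(HC)^{1+\eps}\Big(1+\frac{HC}Q\Big). \]
Indeed, the second sum counts solutions of $hc'\equiv h'c\pmod Q$. Given $h$ and $c'$, the integer $h'c$ has $O(1+HC/Q)$ possible values, and each non-zero value has $O((HC)^\eps)$ factorizations. The solutions with $h'=0$ number $O(C^2(1+H/Q))$, which is acceptable as $C\le H$.

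H\"older's inequality now gives
\begin{align*}
\sum_zn(z)\Lambda(z)&\le\Big(\sum_zn(z)\Big)^{1-\frac2p}\Big(\sum_zn(z)^2\Big)^{\frac1p}\Big(\sum_z\Lambda(z)^p\Big)^{\frac1p}\\
&\preceq H^{1+\eps}CRB^2\Delta(H).
\end{align*}
We conclude by \eqref{eq:ELambda}.\qed

\subsection{The large values inequality}

\begin{proposition}\label{prop:large}
Let $\cX$ and $\cT_\chi$ be as in section \ref{sec:setup}. Suppose that $|L(\half+\alpha+it,f_\chi)|\ge V$ for all $\chi\in\cX$ and $t\in\cT_\chi$. Then in both cases \textup{(I)} and \textup{(II)},
\[ V^2\preceq\frac Q{\sqrt X}+T\Big(\frac{QX\Delta_0}r\Big)^{1/2},\qquad\text{where }\Delta_0=\Delta(XT^2). \]
\end{proposition}

\begin{proof}
By propositions \ref{prop:setup} and \ref{prop:energy}, with $H=2M+X$,
\[ S_o\preceq R\sqrt{Qr}\sum_MM^\eps\min\Big(1,\frac{XT^2}M\Big)\Big[\Big(1+\frac T{\sqrt M}\Big)H\Delta(H)\Big]^{1/2}. \]
The function $\Delta(H)$ is non-increasing, and $\sqrt H\Delta(H)$ is non-decreasing.

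If $M\le XT^2$, then $H\Delta(H)\ll T\sqrt{HX}\,\Delta_0$ and $(1+T/\sqrt M)\sqrt H\ll T\sqrt X$. The bracket is then $O(XT^2\Delta_0)$. If $M>XT^2$, the bracket is $O(M\Delta_0)$, and these terms decay geometrically. Thus $S_o\preceq R\sqrt r\,T\sqrt{QX\Delta_0}$.

Now sum \eqref{eq:amp2} over the $Rr$ pairs $(\chi,t)$ and divide by $Rr$.
\end{proof}

\section{Proof of Theorems \ref{thm:t} and \ref{thm:chi}}\label{sec:proof}
Suppose that $|L(\half+it,f_\chi)|\ge V\ge Q^{1/4}$ at $r$ well spaced points of $[-T,T]$. By lemma \ref{lem:shift}, we then have $|L(\half+\alpha+it,f_\chi)|\gg V/\log Q$ at $\gg r/\log Q$ well spaced points with $|t|\le T+\log Q$. So the bounds that we derive from proposition \ref{prop:large} also hold on the critical line, up to logarithms.

Fix a small $\eta>0$. We always choose
\[ X\asymp Q^{2+\eta}V^{-4}, \]
rounding $B$ and $C$ down to integers. By \eqref{eq:trivial} we have $V^2\ll\Psi(1)\preceq Q$, so $X\gg Q^{\eta/2}$. With this choice, the first term in proposition \ref{prop:large} is absorbed by the left-hand side, and we obtain
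\begin{equation}\label{eq:key}
r\ll Q^{3+2\eta}T^2V^{-8}\Delta_0.
\end{equation}

\subsection{A single character}
Take $R=1$. If $V\ge Q^{3/8+\eta}$, then $X\le\sqrt Q$ and we may use case (I). Here $\Delta_0\ll X^{-1/2}(1+Q^{1/4}/T)$, so
\begin{equation}\label{eq:LV1}
r\ll Q^{2\eta}\,\frac{Q^2T^2+Q^{9/4}T}{V^6}\qquad(V\ge Q^{3/8+\eta}).
\end{equation}
Smaller values contribute $O(Q^{9/4+6\eta}T)$ to the sixth moment. Split $[-T,T]$ into unit intervals, and sort these dyadically by the maximum of $|L(\half+it,f_\chi)|$ on each. Then \eqref{eq:LV1} gives the first bound of theorem \ref{thm:t}. For $T\ge Q^{1/4}$ this implies the second bound as well.

Now let $T\le Q^{1/4}$ and $V^4\ge Q^{5/4+\eta}T$. We use case (II) with $p=3$ and $B=\lfloor Q^{1/4}\rfloor$. Our assumptions give $B,C\le\sqrt Q/T$ and $X\le Q^{3/4}$. By \eqref{eq:LV1} with $r\ge1$ we have $V^6\ll Q^{5/2+O(\eta)}$, so $C\gg Q^{1/12-O(\eta)}$. The choice is therefore admissible, and
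\[ \Delta_0\ll Q^{-1/6}+\Big(\frac{Q^{3/4}}{X^2T^2}\Big)^{1/3}. \]
From \eqref{eq:key} we obtain
\begin{equation}\label{eq:LV2}
r\ll Q^{2\eta}\Big(\frac{Q^{17/6}T^2}{V^8}+\frac{Q^{23/12}T^{4/3}}{V^{16/3}}\Big)\qquad(V^4\ge Q^{5/4+\eta}T).
\end{equation}
Taking $r=1$ shows that
\begin{equation}\label{eq:point}
V\preceq Q^{23/64}T^{1/4}\qquad(T\le Q^{1/4}).
\end{equation}

We use \eqref{eq:LV2}, \eqref{eq:point} and the trivial bound $r\preceq T$. Up to a factor $Q^{O(\eta)}$, they show that $rV^6$ is at most
\[ T^{1/4}\big(Q^{17/6}T^2\big)^{3/4}+Q^{23/12}T^{4/3}\big(Q^{23/64}T^{1/4}\big)^{2/3}=Q^{17/8}T^{7/4}+Q^{69/32}T^{3/2}. \]
The values with $V^4<Q^{5/4+\eta}T$ contribute $O(Q^{15/8+2\eta}T^{5/2})$ to the sixth moment, which is acceptable because $T\le Q^{1/4}$. As $\eta$ is arbitrary, theorem \ref{thm:t} follows.\qed

\subsection{Many characters}
Take $r=1$ and $T\le Q^{1/4}$. Define $\delta>0$ by
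\[ V^8=Q^3T^2\delta^2,\qquad\text{so that}\qquad X\asymp\frac{Q^{1/2+\eta}}{T\delta}. \]
By \eqref{eq:point} we have $\delta\le Q^{-1/16+\eta}$.

Any $B$ with
\begin{equation}\label{eq:Brange}
Q^{3\eta}\delta^{-2}\le B\le Q^{1/4}
\end{equation}
is admissible in case (II). Indeed, \eqref{eq:Brange} implies that $X\le Q^{5/8}$, that $B,C\le\sqrt Q/T$, and that $B,C\ge Q^{1/20}$.

For such $B$ we have $Q/(XT^2C)\ll\delta^2B$ and $\delta^2B\ge1$. Moreover \eqref{eq:key} reads $\delta^2\ll Q^{2\eta}\Delta_0$, and the term $1/B$ in $\Delta_0$ is absorbed by the left-hand side. Hence
\begin{equation}\label{eq:many}
\delta^{2p-2}\ll Q^{2p\eta}\Big(\frac1{RB^{p-2}}+\frac B{\sqrt Q}\Big)\qquad(p=2,3).
\end{equation}

If $\delta\ge Q^{-1/8+3\eta}$, take $p=2$ and $B=Q^{3\eta}\delta^{-2}$. If $\delta\ge Q^{-1/12+2\eta}$, we may also take $p=3$ and $B=Q^{1/2-7\eta}\delta^4$. Both choices satisfy \eqref{eq:Brange}, and in both the last term of \eqref{eq:many} is absorbed. We find that
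\begin{align}
R&\ll Q^{4\eta}\delta^{-2}&&(\delta\ge Q^{-1/8+3\eta}),\label{eq:R1}\\
R&\ll Q^{13\eta-1/2}\delta^{-8}&&(\delta\ge Q^{-1/12+2\eta}).\label{eq:R2}
\end{align}
Since $\delta=Q^{-1/8}$ corresponds to $V=Q^{11/32}T^{1/4}$, the bound \eqref{eq:R1} is the second assertion of theorem \ref{thm:chi}.

For the first assertion, note that $V^{32}=Q^{12}T^8\delta^8$. Use \eqref{eq:R2} where it applies and \eqref{eq:R1} otherwise. This gives $RV^{32}\ll Q^{23/2+O(\eta)}T^8$ whenever $\delta\ge Q^{-1/8+3\eta}$. By \eqref{eq:second}, the remaining characters contribute
\[ \ll Q^{O(\eta)}\,QT\big(Q^{11/32}T^{1/4}\big)^{30}=Q^{\frac{181}{16}+O(\eta)}T^{\frac{17}2}, \]
which is acceptable because $T\le Q^{1/4}$. A dyadic summation over $V$ proves theorem \ref{thm:chi}.\qed

\subsection{Proof of Corollary \ref{cor}}
Part (1) follows from \eqref{eq:LV1} with $r=1$ and from \eqref{eq:point}.

For part (2), the exceptional set has measure $\preceq1$ when $Q\le T^4$, by theorem \ref{thm:t}. When $Q\ge T^4$, we apply \eqref{eq:LV2} with $V=(QT)^{1/3}$. The measure is then
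\[ \preceq Q^{1/6}T^{-2/3}+Q^{5/36}T^{-4/9}, \]
and this is smaller than $T$ by a fixed power when $Q\le T^{10-\kappa}$.

For part (3), put $V_0=(QT)^{1/3}+Q^{11/32+\eps}T^{1/4}$. By \eqref{eq:second}, values below $V_0$ contribute $\preceq QTV_0^2$, which is acceptable. If $Q\le T^4$, part (1) shows that all values are $\preceq V_0$, and we are done. If $Q\ge T^4$, theorem \ref{thm:chi} shows that the values above $V_0$ contribute
\[ \preceq T\cdot Q^3T^2V_0^{-4}\le(QT)^{5/3}. \]
This completes the proof.\qed

\end{document}
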